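# Every slope characterizes the unknot among null-homotopic knots in every closed 3-manifold

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Three-manifolds are connected and oriented, and $\cong$ means orientation-preserving diffeomorphism. The unknot $U\subset Y$ is the boundary of an embedded disc. Put $L(p,q)=S^3_{p/q}(U)$, so that $Y_{p/q}(U)=Y\#L(p,q)$.

Kronheimer, Mrowka, Ozsváth and Szabó [KMOS] proved that $S^3_r(K)\cong S^3_r(U)$ implies $K=U$. We remove the restriction on the ambient manifold.

**Theorem A.** *Let $Y$ be any closed 3-manifold and $K\subset Y$ a null-homotopic knot. If $Y_r(K)\cong Y_r(U)$ for some $r\in\mathbb Q$, then $K$ is the unknot.*

**Previous results.** The best results known to me are the following.

- Gainullin [Gai] proved the statement for null-homologous knots when $Y$ is a Heegaard Floer L-space.
- The case $r=0$ is due to Hom–Lidman [HL] and Ni [Ni].
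- The case $r=\pm1/q$ is the oriented knot complement problem for null-homotopic knots. Daemi–Lidman [DL] solved it under an algebraic condition on $\pi_1Y$. Lee [Lee, §1.2] records a solution for all $Y$ (reference [11] there). I know that solution only through Lee's account, and do not use it.

**What is new.** Theorem A settles all slopes $p/q$ with $|p|\ge2$, with no hypothesis on $Y$. The main case is an integer slope in a rational homology sphere that is not an L-space. That case also implies the case $1/q$, by cabling. I do not treat general null-homologous knots, since that would include the oriented knot complement conjecture for them.

The analytic input concerns framed instanton homology $I^\#$ over $\mathbb C$. It makes no nondegeneracy assumption on representations.

**Theorem B.** *Let $Y$ be a rational homology sphere. Let $X:Y\to Y$ be a negative definite cobordism made of 2-handles, such that the inclusions of both ends are isomorphisms on $\pi_1$. Let $w_1,\dots,w_k\in H_2(X;\mathbb Z)$ each have odd intersection with some integral class. Then for all $c_i\in\mathbb C$ the map*
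$$I^\#(X)+\sum_i c_i\,I^\#(X,w_i)$$
*is invertible.*

The use of flat connections on a surgery trace to study null-homotopic knots follows [DL]. The descending induction on the slope (§6) and the summation of correction terms (§7) adapt ideas of [KMOS].

Section 2 reduces Theorem A to integer surgery on rational homology spheres. Sections 3 and 4 collect tools, §5 proves Theorem B, and §6 treats integer surgery. Section 7 is needed only when $\pi_1Y$ has torsion.

Throughout, $\pi=\pi_1Y$ and $E$ is the exterior of $K$. The group $\pi_1\partial E$ dies in $\pi$, so $\pi_1E\to\pi$ factors through an epimorphism
$$f:\pi_1Y_r(K)\to\pi .$$
Closed 3-manifold groups are residually finite, hence Hopfian.

## 2. Reduction to integer surgery

We quote five results.

**(Ni)** [Ni, Theorem 1.1] If $K$ is nontrivial and null-homotopic and $E$ has no $S^1\times S^2$ summand, then $Y_0(K)$ has no such summand.

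**(Gabai)** [Ga, Theorem 1.8] An *I-cobordism* is a compact 3-manifold bounded by two tori, each injecting on $H_1$. Let $M$ be irreducible with boundary an incompressible torus. Let $S\subset M$ be a closed norm-minimizing surface in a nonzero class. Suppose every I-cobordism in $M\setminus S$ containing $\partial M$ is a product. Then every filling, with at most one exception, has a taut foliation that contains $S$ and is transverse to the core. Such a filling is irreducible, and its core has infinite order in $\pi_1$.

**(Scharlemann)** [Sch] Consider a knot in a manifold with compressible boundary, whose exterior is irreducible and $\partial$-irreducible. If a nontrivial surgery is reducible, then the knot is a cable and the slope is the cabling slope.

**(Cables)** [Go] The cabling slope is integral. For a cable of $J$ with winding number $b\ge2$, this surgery gives the sum of a lens space of order $b$ and a surgery on $J$ at distance $b$ from the meridian. For the $(1,b)$-cable $C$ of a null-homologous $J$, we have $Y_b(C)\cong Y_{1/b}(J)\#L(b,1)$.

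**(CGLS)** [CGLS, Theorem 2.0.3] Let $E$ be irreducible with incompressible torus boundary and $b_1(E)=1$. Suppose $E(r)$ is reducible, but is neither $S^1\times S^2$ nor a sum of two lens spaces. Then $E$ contains a closed incompressible surface that stays incompressible in every filling at distance greater than $1$ from $r$.

The next lemma is essentially known; compare [La, Theorem A.21].

**Lemma 2.1.** *Let $b_1(Y)>0$. Let $J\subset Y$ have finite order in $\pi$ and irreducible exterior $E$, and let $\gamma$ be a non-meridional slope. Then the core of $E(\gamma)$ has infinite order. Moreover $E(\gamma)$ is irreducible unless $J$ is a cable with cabling slope $\gamma$.*

*Proof.* Since $b_1(E)\ge2$, there is a closed norm-minimizing surface $S\subset E$ in a nonzero class. Let $Q\subset E\setminus S$ be an I-cobordism from $\partial E$ to a torus $T$, and put $M=\overline{E\setminus Q}$. The manifold $M$ is irreducible and contains $S$, so $T$ is incompressible. By Haken finiteness we may take $Q$ maximal. Then (Gabai) applies to $M$.

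Rational homology in $Q$ gives a bijection $\gamma\mapsto\gamma'$ from slopes on $\partial E$ to slopes on $T$. For any slope $\gamma$, write $Q(\gamma)=Q_\gamma\#Z_\gamma$ with $Z_\gamma$ closed and $Q_\gamma$ irreducible. The core has infinite order in $H_1(Q_\gamma)$. Either $T$ is incompressible in $Q_\gamma$, or $Q_\gamma$ is a solid torus with meridian $\gamma'$.

Call $\gamma$ *bad* if $Q_\gamma$ is a solid torus and $\gamma'$ is Gabai's exceptional slope. If $\gamma$ is not bad, then $M\cup Q_\gamma$ is irreducible and $\pi_1Q_\gamma$ injects into its fundamental group, so the core has infinite order. Hence the meridian is bad, and no other slope is.

For non-meridional $\gamma$, it follows that $E(\gamma)$ is reducible only if $Q(\gamma)$ is. Apply (Scharlemann) to $J$ in the meridional filling of $Q$. ∎

**Proposition 2.2.** *If Theorem A fails, it fails with $b_1(Y)=0$, $E$ irreducible, and $r$ a positive integer.*

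*Proof.* Take a counterexample. Splitting closed summands off $E$ and using uniqueness of prime decompositions, we may assume $E$ is irreducible. Its boundary is incompressible because $K$ is nontrivial. By (Ni), $r\ne0$. Reversing orientation if necessary, $r=p/q$ with $p,q>0$. By [KMOS] and [Gai], $Y$ is not $S^3$ or a lens space.

*Suppose $b_1(Y)>0$.* If $p=1$, then $f$ is an isomorphism by the Hopf property. The core of the filling is then null-homotopic, contradicting Lemma 2.1.

If $p\ge2$, Lemma 2.1 shows that $K$ is a cable of a knot $J$. Also $Y_r(K)=Y'\#L'$, where $L'$ is a lens space and $Y'$ is a non-integral surgery on $J$. The knot $J$ has finite order and irreducible exterior, so $Y'$ is irreducible by Lemma 2.1. Comparing prime decompositions gives $Y\cong Y'$. Thus $\pi$ is torsion-free and $J$ is null-homotopic. This contradicts the case $p=1$.

*Suppose $b_1(Y)=0$ and $p,q\ge2$.* By (CGLS), some closed connected surface $F\subset E$ is incompressible in $Y$. It is also incompressible in $Y_r(K)$, because $\pi_1F\to\pi$ factors through $f$.

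Let $P\subset Y$ be the side of $F$ containing $K$. Then $K$ is null-homotopic in $P$. The other side is irreducible, so $P_r(K)$ is reducible. Let $P'$ be the prime summand of $P$ containing the boundary, and put $Y^*=P\cup_F(-P')$. Then $b_1(Y^*)\ge b_1(P')>0$, the exterior of $K$ in $Y^*$ is irreducible, and $Y^*_r(K)$ is reducible. Since $q\ge2$, this contradicts Lemma 2.1.

*Suppose $b_1(Y)=0$ and $r=1/q$ with $q\ge2$.* The $(1,q)$-cable $C$ of $K$ is nontrivial and null-homotopic, and has irreducible exterior. It satisfies $Y_q(C)\cong Y\#L(q,1)$, so it is a counterexample of the required kind. ∎

## 3. Twisted signatures

Let $\rho$ be an $n$-dimensional unitary representation of $\pi_1M$, for a closed 3-manifold $M$. Write $h^i(M,\rho)$ for the twisted Betti numbers. Let $\sigma(M,\rho)$ be the rho-invariant of [APS], normalized by
$$\sigma(\partial T,\rho)=\operatorname{sign}_\rho T-n\operatorname{sign}T .$$
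It is additive under connected sum. It is locally bounded in $\rho$, hence bounded for fixed $n$.

Let $T:Y\to M$ be obtained by attaching $m$ 2-handles along null-homotopic knots. Then $T\simeq Y\vee\bigvee^mS^2$, so $H_2(T;\rho)=H_2(Y;\rho)\oplus(\mathbb C^n)^m$. The first summand lies in the radical of the intersection form. Let $\Lambda_\rho$ be the form on the second.

By duality, the cokernel of $H_2(T;\rho)\to H_2(T,M;\rho)$ is the cokernel of $\Lambda_\rho$. Therefore
$$h^1(M,\rho)-h^1(Y,\rho)=\operatorname{null}\Lambda_\rho,\qquad \sigma(M,\rho)-\sigma(Y,\rho)=\operatorname{sign}\Lambda_\rho-n\operatorname{sign}T.\tag{1}$$

## 4. Framed instanton homology

We abbreviate $I^\#$ to $I$. The group $I(M,\lambda)$ is a natural direct summand of Floer's instanton homology of $M\#T^3$, for the bundle dual to $\lambda$ plus a circle factor of $T^3$. Handle cobordisms carry a vertical base arc. We suppress overall signs coming from homology orientations.

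Let $X$ be a cobordism between rational homology spheres with $b_1(X)=0$. Baldwin and Sivek [BS, Theorem 1.16] give a finite decomposition $I(X)=\sum_sI(X;s)$ over homomorphisms $s:H_2(X)\to\mathbb Z$, with these properties.

- **(D1)** $I(X;s)=0$ unless $s(x)\equiv x\cdot x \pmod 2$ for all $x$.
- **(D2)** $I(X_2;s_2)I(X_1;s_1)=I(X_1\cup X_2;s)$ if $s$ restricts to $s_1$ and $s_2$. Such an $s$ is unique. If none exists, the composite is $0$.
- **(D3)** For a blow-up with exceptional class $e$, the map $I(X\#\overline{\mathbb{CP}}^2;s)$ is $\frac12I(X;s|_X)$ if $s(e)=\pm1$, and $0$ otherwise.
- **(D4)** $I(X,w)=\sum_s(-1)^{(s(w)+w\cdot w)/2}I(X;s)$ for $w\in H_2(X)$.

Let $K$ be null-homologous in a rational homology sphere $Y$, and write $Y_n=Y_n(K)$. For $n\ge1$, let $C_n:Y_n\to Y_{n+1}$ and $W_n:Y_n\to Y$ be the 2-handle cobordisms of the surgery triangles. The group $H_2(W_n)$ has a generator $\Sigma_n$ of square $-n$. As in [KMOS, §3],
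$$C_n\cup W_{n+1}=W_n\#\overline{\mathbb{CP}}^2,\qquad \Sigma_{n+1}=\Sigma_n+e,\qquad H_2(C_n)=\langle\Sigma_n-ne\rangle.\tag{2}$$
Put $N=\dim I(Y)$ and $d_n=\dim I(Y_n)$.

**Lemma 4.1.** *Let $n\ge1$.*

(a) *$d_{n+1}\le d_n+N$.*

(b) *If $I(W_{n+1},w)$ is onto for all $w$, then $d_n=d_{n+1}-N$ and some $I(C_n,w')$ is injective.*

(c) *If $I(W_1)$ is an isomorphism, then $Y_0$ has an $S^1\times S^2$ summand.*

*Proof.* In Floer's triangle [Sca, Theorem 2.1 and §3], any one of the three manifolds may carry the bundle dual to its core. Choosing $Y$, whose core is null-homologous, gives an exact triangle
$$I(Y)\to I(Y_n)\to I(Y_{n+1})\to I(Y).$$
For both $W_{n+1}$ and $C_n$, the group $H_2(\,\cdot\,;\mathbb Z/2)$ is generated by the integral generator and classes from the boundary. (For $C_n$, view the handle as attached to the end with odd surgery coefficient.) Boundary classes only change the bundle identifications at the ends. So, up to automorphisms of source and target, the last two maps are $I(C_n,w')$ and $I(W_{n+1},w)$ for integral classes $w',w$. This proves (a) and (b).

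For (c), use the triangle $I(Y)\to I(Y_0,\mu)\to I(Y_1)\to I(Y)$, where $\mu$ is the meridian. Up to automorphisms, its last map is $I(W_1)$ or $I(W_1,\Sigma_1)$. The bundle is constructed locally near the surgery, so the alternative does not depend on $(Y,K)$. For the unknot in $S^3$ we have $I(S^1\times S^2,\mu)=0$, and $I(W_1,\Sigma_1)=0$ by (D3) and (D4). Exactness therefore forces the map to be $I(W_1)$. The hypothesis of (c) now gives $I(Y_0,\mu)=0$.

Suppose $Y_0$ has no $S^1\times S^2$ summand. Then it is the sum of a rational homology sphere and an irreducible manifold carrying an admissible bundle. The first has nonzero $I$ by [Sca, Corollary 1.4]. The second has nonzero $I$ by [KM1, Theorem 7.21] and [Sca, Theorem 1.3]. The Künneth formula [Sca, §7] gives a contradiction. ∎

## 5. Proof of Theorem B

Write $X:Y_-\to Y_+$ and $\pi=\pi_1X$. We use the standard theory of holonomy perturbations [D2, §5.5], [KM2, §3].

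### Step 1. Localizing the handles

Viewed from $Y_+$, the $m$ handles are attached along null-homotopic knots. This link is obtained from an unlink in a ball by crossing changes along disjoint arcs. A regular neighbourhood of the ball and the arcs is a handlebody $H_+$ in which every component is null-homotopic (compare [BW, §5]).

Let $Z=\overline{Y_+\setminus H_+}$. Then
$$X=([0,1]\times Z)\cup B,\qquad Y_\pm=Z\cup H_\pm,\qquad B\simeq H_+\vee\textstyle\bigvee^mS^2 .$$
The spheres form a basis of $H_2(X)$. By general position, $\pi_1Z$ surjects onto $\pi_1Y_+$, and hence onto $\pi_1Y_-$.

For $\rho:\pi_1B\to SU(2)$, let $\Lambda(\rho)$ be the intersection form on $H_2(B;\operatorname{ad}\rho)=\mathfrak{su}(2)^m$. It depends continuously on $\rho$.

**Claim 1.** *If $\rho$ factors through $\pi$, then $\Lambda(\rho)$ is negative definite.*

Both ends have fundamental group $\pi$, so their twisted first Betti numbers agree. By (1), $\Lambda(\rho)$ is nondegenerate. Its positive index $b^+(\rho)$ is therefore constant on each of the finitely many components of $\operatorname{Hom}(\pi,SU(2))$.

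The oriented identification $Y_-=Y_+=Y$ gives an automorphism $g$ of $\pi$. By (1), with a fixed sign,
$$2b^+(\rho)=\pm\big(\sigma(Y,\operatorname{ad}\rho g)-\sigma(Y,\operatorname{ad}\rho)\big).$$
Thus the partial sums of $\sum_kb^+(\rho g^k)$ telescope and are bounded. The terms are nonnegative and periodic, because $g$ permutes the components. So they vanish.

**Claim 2.** *If $\rho$ factors through $\pi$, every representation of $\pi_1H_-$ near $\rho|_{H_-}$ factors through $\pi_1B$.*

The map $\pi_1H_-\to\pi_1B$ is onto. Nondegeneracy of $\Lambda(\rho)$ makes $H_2(B;\operatorname{ad}\rho)\to H_2(B,H_-;\operatorname{ad}\rho)$ onto. Hence $H_-$ and $B$ have the same twisted $H^0$ and $H^1$. Their representation varieties therefore have the same Zariski tangent space at $\rho$.

Since $\pi_1B$ is free, its variety is a manifold of that dimension. The variety of $\pi_1H_-$ contains it, and locally lies in a manifold of the same dimension. So the two agree near $\rho$.

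### Step 2. A product perturbation

From now on, sum $Z$ and $Y_\pm$ with $T^3$, and $X$ with $[0,1]\times T^3$, keeping the same notation. Represent the $w_i$ by surfaces inside $B$. Connections have fixed determinant, and $F$ denotes traceless curvature. The flat connections on $Y_\pm$ are irreducible and form compact sets modulo gauge.

Every nonzero class in $H^1(Y_\pm;\operatorname{ad}A)$, for $A$ flat, is detected by the derivative of a holonomy cylinder function. That derivative depends only on the homotopy classes of the loops, so we may put the loops in $\operatorname{int}Z$. By compactness, finitely many such functions suffice for both ends.

By Sard's theorem, some arbitrarily small linear combination $h$ makes $\mathrm{CS}+h$ nondegenerate on both ends. The critical point equation has the form $F_A+v(A)=0$. Here $v(A)$ is a 2-form supported in $\operatorname{int}Z$ and depending only on $A|_Z$.

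Attach cylindrical ends to $X$, with a metric that is a product on $\mathbb R\times Z$. For a connection $\mathbb A$ with slices $A_t$ on $\{t\}\times Z$, put
$$\mathbb F(\mathbb A)=F_{\mathbb A}+v(A_t),\qquad \mathcal E(\mathbb A)=\int\operatorname{tr}(\mathbb F\wedge\mathbb F).$$
We use the equation $\mathbb F^+=0$, which is the usual perturbed gradient flow on the ends. Its solutions satisfy $\mathcal E=\|\mathbb F\|^2\ge0$.

Suppose $\mathbb A$ has critical limits $\alpha$ on $Y_-$ and $\beta$ on $Y_+$. We have $v\wedge v=0$, and the cross term in $\mathcal E$ is a constant times $\int\frac d{dt}h(A_t)\,dt$. So $\mathcal E$ differs from the Chern–Weil integral by terms depending on $\alpha$ and $\beta$ separately. The index theorem for the adjoint bundle then gives
$$\operatorname{ind}\mathbb A=\kappa\,\mathcal E(\mathbb A)+\ell_-(\alpha)-\ell_+(\beta).\tag{3}$$
Here $\kappa>0$ is universal, and the functions $\ell_\pm$ do not depend on $w\in\{0,w_1,\dots,w_k\}$.

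### Step 3. Solutions of energy zero

A solution with $\mathbb F=0$ is flat on $B$. In temporal gauge it is constant on $\mathbb R\times Z$ and on the ends. A flat $SO(3)$ bundle is trivial on every sphere, so no such solution exists for any $w_i$.

Take $w=0$. From either end, $X$ is built by attaching 2-handles in the flat region. A critical point on $Y_\pm$ therefore extends to a zero-energy solution exactly when its holonomy on $H_\pm$ factors through $\pi_1B$. The extension is unique up to gauge.

On $Y_+$ this condition always holds. On $Y_-$ it holds for small $h$, by Claim 2 and the convergence of critical points to flat connections as $h\to0$.

We obtain a bijection $\alpha\mapsto\alpha'$ between the two critical sets. There is one zero-energy solution $\mathbb A_\alpha$ from $\alpha$ to $\alpha'$ for each $\alpha$, and there are no others. By Claim 1 and continuity, for small $h$ the holonomy $\rho$ of each $\mathbb A_\alpha|_B$ has $\Lambda(\rho)$ negative definite. Fix such an $h$.

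### Step 4. These solutions are regular of index zero

Let $\mathbb A=\mathbb A_\alpha$, with constant slice $A$, and let $D$ be the linearization of $\mathbb F$. Off $\mathbb R\times Z$ it is the flat differential $d_{\mathbb A}$. On $\mathbb R\times Z$,
$$D(a_t+c\,dt)=D_3a_t+dt\wedge(\dot a_t-d_Ac),\qquad D_3=d_A+dv_A .$$
The operator $dv_A$ is a Hessian, so it is symmetric for the wedge pairing. Gauge invariance and $F_A+v(A)=0$ give $D_3d_A=0$ and $d_AD_3=0$.

Call a 2-form $\omega$ *closed* if $d_{\mathbb A}\omega=0$ in the flat region and, writing $\omega=b_t+dt\wedge e_t$ on $\mathbb R\times Z$,
$$d_Ab_t=0,\qquad \dot b_t=D_3e_t .$$
Then $Dd_{\mathbb A}=0$, and every $Da$ is closed. Integration by parts shows that $\omega$ is closed exactly when $\int\langle Da\wedge\omega\rangle=0$ for all compactly supported $a$. For closed $\omega$, on any truncation $X_T$ of the ends, it also gives
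$$\int_{X_T}\langle Da\wedge\omega\rangle=\int_{\partial X_T}\langle a\wedge\omega\rangle.\tag{4}$$

We show that the Fredholm operator $d_{\mathbb A}^*\oplus D^+$ is invertible. Elements of its kernel and cokernel are smooth and decay exponentially.

*Kernel.* Suppose $D^+a=0$ and $d^*_{\mathbb A}a=0$. Taking $\omega=Da$ in (4) gives $Da=0$. On the positive end and on $\mathbb R\times Z$, we then have $a=d_{\mathbb A}\zeta$ with $\zeta=-\int_t^\infty c$.

This primitive extends over $B$, because $H^1(B,H_+;\operatorname{ad}\rho)=0$. It extends boundedly over the negative end by integration in $t$. Hence $\|a\|^2=\langle\zeta,d_{\mathbb A}^*a\rangle=0$.

*Cokernel.* Let $(\zeta,\omega)$ be orthogonal to the image. Testing against $a=d_{\mathbb A}\zeta$ gives $\zeta=0$. So $\omega$ is self-dual and closed.

Since $\Lambda(\rho)$ is nondegenerate, there is $y\in H_2(B;\operatorname{ad}\rho)$ whose Poincaré dual $\eta$, supported in $\operatorname{int}B$, has the same periods on $B$ as $\omega$. Put $\omega'=\omega-\eta$. Then $\int\langle\omega'\wedge\eta\rangle=0$.

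On the positive end and on $\mathbb R\times Z$, we have $\omega'=Da$ with $a=-\int_t^\infty e$. The obstruction to extending this primitive over $B$ lies in
$$H^2(B,H_+;\operatorname{ad}\rho)=H_2(B;\operatorname{ad}\rho)^* .$$
It is given by the periods of $\omega'$, so it vanishes. Extend $a$ boundedly over the negative end by integration in $t$. Now (4) gives $\int\langle\omega'\wedge\omega'\rangle=0$. Therefore
$$\|\omega\|^2=\int\langle\omega\wedge\omega\rangle=\Lambda(\rho)(y,y)\le0,$$
and $\omega=0$.

In particular, (3) gives $\ell_+(\alpha')=\ell_-(\alpha)$.

### Step 5. Triangularity

Add the usual auxiliary perturbations on the ends and collars, so that all moduli spaces are regular. They can be arbitrarily small. Those on the ends can vanish near the critical points and create no new ones.

Counting index-zero solutions defines chain maps $m_w$. These induce the usual cobordism maps: the term $v$ on $[0,1]\times Z$ obeys the same slicewise estimates as on a cylinder, so turning it off there gives the standard chain homotopy.

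By (3), an index-zero connection from $\alpha$ to $\beta'$ has $\kappa\mathcal E=\ell_-(\beta)-\ell_-(\alpha)$. Suppose this number is at most $0$, and take solutions for a sequence of auxiliary perturbations tending to zero. A subsequence converges, up to bubbling and breaking, to a solution of $\mathbb F^+=0$.

Each bubble and each nonconstant trajectory has positive energy, so none occurs, and the limit has energy zero. Thus $w=0$, $\beta=\alpha$, and the limit is $\mathbb A_\alpha$. By Step 4 and the implicit function theorem, there is exactly one perturbed solution near $\mathbb A_\alpha$.

For small auxiliary perturbations we conclude that
$$\Big(m_0+\sum c_im_{w_i}\Big)(\alpha)=\pm\alpha'+\sum_{\ell_-(\beta)>\ell_-(\alpha)}n_{\alpha\beta}\,\beta' .$$
This chain map is bijective, which proves Theorem B. ∎

## 6. Integer surgeries

**Proposition 6.1.** *Let $K$ be null-homotopic in a rational homology sphere $Y$, and let $p\ge1$. Suppose $Y_p(K)\cong Y\#L(p,1)$ by a diffeomorphism for which $f(\pi_1L(p,1))=1$. Then $I(W_1)$ is an isomorphism.*

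For $p=1$, this is Theorem B with $X=W_1$, by the Hopf property. Assume $p\ge2$.

### Step 1. Generating functions

Let $\mathcal I=I(Y)$. Let $F_{n,j}=I(W_n;s)$, where $s(\Sigma_n)=2j-n$, and put
$$F_n=\sum_jF_{n,j}t^j:I(Y_n)\to\mathcal I[t^{\pm1}],\qquad P_n=\operatorname{im}F_n .$$
Let $G_{n,u}=2I(C_n;s)$, where $s(\Sigma_n-ne)=2u$. By (2), (D2) and (D3),
$$F_{n+1}G_{n,u}=F_{n,u}\,t^u+F_{n,u+n}\,t^{u+n+1}.\tag{5}$$
Consequently,
$$z=\textstyle\sum z_jt^j\in P_n\ \Longrightarrow\ z_ut^u+z_{u+n}t^{u+n+1}\in P_{n+1}\quad\text{for all }u.\tag{6}$$

For the unknot, $W_1$ is a blown-up product, so $P_1=(1+t)\mathcal I$. By (6) and induction, $P_p$ contains every $\sum_{j=0}^pz_jt^j$ with $z_0=z_p$. Together with Lemma 4.1(a), this shows that $\dim I(Y_p(U))=pN$ and that $F_p$ is injective for the unknot.

Let $V:Y=Y_1(U)\to Y_p(U)$ be $C_1\cup\dots\cup C_{p-1}$ for the unknot. By (2), $V\cup W_p(U)$ is a $p$-fold blow-up of the product, and $H_2(V)$ is the negative root lattice $A_{p-1}$. Injectivity of $F_p$, with (D2) and (D3), gives
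$$I(V;s)\ne0\ \Longrightarrow\ |s(x)|\le2\ \text{ whenever }x\cdot x=-2.\tag{7}$$

### Step 2. Applying Theorem B

Return to $K$, and use the given diffeomorphism to form $X=V\cup W_p(K):Y\to Y$. It is negative definite of rank $p$. Since $f$ kills $\pi_1L(p,1)$, van Kampen's theorem shows that the outgoing end induces an isomorphism on $\pi_1$. The incoming end induces a surjection, hence an isomorphism. So Theorem B applies.

By duality, the form on $H_2(X)$ is unimodular. Glue the two ends together and apply Donaldson's theorem [D1]: the form is diagonal, with a basis $e_1,\dots,e_p$.

Up to isometry, an $A_{p-1}$ chain in this lattice is $\{e_i-e_{i+1}\}$. The only exception has $p=4$ and orthogonal complement $\langle-1\rangle$. It is excluded because $\Sigma_p$ is primitive, orthogonal to $H_2(V)$, and of square $-p$. So we may assume
$$\Sigma_p=e_1+\dots+e_p,\qquad H_2(V)=\Sigma_p^\perp .$$

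Identify $s$ with the vector $(s(e_i))$. For $\varepsilon\in\{\pm1\}^p$, property (D4) gives
$$T_\varepsilon:=\sum_{s\equiv\varepsilon\ (4)}I(X;s)=2^{-p}\sum_{J\subset\{1,\dots,p\}}\Big(\prod_{i\in J}\varepsilon_i\Big)\,I\Big(X,\sum_{i\in J}e_i\Big).$$
By Theorem B, every $T_\varepsilon$ is invertible. So is $T_{\mathbf 1}+T_{-\mathbf 1}$, where $\mathbf 1=(1,\dots,1)$.

By (D1) and (7), a class with $I(X;s)\ne0$ has the form $s=\varepsilon'+c\mathbf 1$, with $\varepsilon'\in\{\pm1\}^p$ and $c$ even. If also $s\equiv\varepsilon\pmod4$, then either $\varepsilon'=\varepsilon$ and $c\equiv0$, or $\varepsilon'=-\varepsilon$ and $c\equiv2\pmod 4$. If $\varepsilon$ has $k$ positive entries, it follows that $s(\Sigma_p)=2j-p$ with $j\equiv\pm k\pmod{2p}$.

Put $\mathcal A_j=\operatorname{im}F_{p,j}$. Surjectivity of the $T_\varepsilon$ gives
$$\sum_{j\equiv\pm k\ (2p)}\mathcal A_j=\mathcal I\qquad(k=0,1,\dots,p).\tag{8}$$
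Moreover, $F_pI(V;0)$ involves only powers of $t^p$, and its value at $t=1$ is $T_{\mathbf 1}+T_{-\mathbf 1}$. Hence
$$\text{every }x\in\mathcal I\text{ equals }z(1)\text{ for some }z\in P_p\cap\mathcal I[t^{\pm p}].\tag{9}$$

### Step 3. Large slopes

Consider the finite filtrations $\mathcal L_k=\sum_{j\le k}\mathcal A_j$ and $\mathcal R_k=\sum_{j\ge k}\mathcal A_j$ of $\mathcal I$. Any two flags have a common adapted basis. So there are a basis $x_1,\dots,x_N$ and integers $a_i,b_i$ with
$$\mathcal L_k=\langle x_i:a_i\le k\rangle,\qquad \mathcal R_k=\langle x_i:b_i\ge k\rangle .$$
Then $\mathcal A_j\subset\langle x_i:a_i\le j\le b_i\rangle$. By (8), each interval $[a_i,b_i]$ meets all $p+1$ classes $\pm k\bmod2p$. Thus
$$b_i-a_i\ge p,\quad\text{and equality forces }p\mid a_i.\tag{10}$$

Take $m$ large. Iterating (6) shows that $P_m$ contains the binomials
$$z_ut^u+z_{u+p}t^{u+m}\qquad(z\in P_p,\ u\in\mathbb Z).\tag{11}$$
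Applying (6) with index $u$ and then with index $u-p-1$ gives $\mathcal A_ut^{u+1}\subset P_{p+2}$. Also, $xt^k\in P_n$ implies that $xt^k$ and $xt^{k+1}$ lie in $P_{n+1}$. So $\mathcal A_jt^k\subset P_m$ whenever $k-m+p<j<k$.

For large $m$, this window of indices $j$ is longer than the support of the $\mathcal A_j$. The sum over the window is then $\mathcal L_{k-1}\cap\mathcal R_{k-m+p+1}$. Therefore $P_m$ contains
$$\mathcal Q=\langle x_it^k:a_i<k<b_i+m-p\rangle .$$

Modulo $\mathcal Q$, the binomial (11) involves only the $x_it^u$ with $a_i=u$ and the $x_it^{u+m}$ with $b_i=u+p$. Its first component takes all values, since $\mathcal A_u$ surjects onto $\mathcal L_u/\mathcal L_{u-1}$. So the binomials add at least $N$ dimensions. Lemma 4.1(a) and $d_p=pN$ now give
$$mN\ \ge\ d_m\ \ge\ \dim P_m\ \ge\ \dim\mathcal Q+N\ =\ mN+\sum_i(b_i-a_i-p).$$
By (10), equality holds throughout. Thus $b_i=a_i+p$ and $p\mid a_i$, and $F_m$ is injective.

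Put $\mathcal I^a=\langle x_i:a_i=a\rangle$. Equality also shows that, modulo $\mathcal Q$, the binomials with $u=a$ form the graph of an endomorphism $\Theta_a$ of $\mathcal I^a$. Define
$$\mathcal S_n=\bigoplus_a\Big\{\sum_{j=a}^{a+n}y_jt^j:\ y_j\in\mathcal I^a,\ y_{a+n}=\Theta_ay_a\Big\}.$$
Then $\dim\mathcal S_n=nN$, and we have shown that $F_m$ is an isomorphism onto $\mathcal S_m$.

### Step 4. Descent

Let $n\ge1$, and suppose $F_{n+1}$ is an isomorphism onto $\mathcal S_{n+1}$. We prove the same for $n$.

The space $\mathcal S_{n+1}$ contains each $\mathcal I^at^{a+1}$. By (D4), every $I(W_{n+1},w)$ is therefore onto. By Lemma 4.1(b), $d_n=nN$ and some linear combination of the $G_{n,u}$ is injective. If $F_nx=0$, then (5) gives $G_{n,u}x=0$ for all $u$, so $x=0$. Hence $F_n$ is injective and $\dim P_n=nN$.

Let $z\in P_n$, with $\mathcal I^a$-component $\sum y_jt^j$. If $y_j\ne0$, then (6) with $u=j$ and $u=j-n$ shows that both $j$ and $j+1$ lie in $[a,a+n+1]$. Thus $j\in[a,a+n]$. Taking $u=a$ gives $y_{a+n}=\Theta_ay_a$. So $P_n\subset\mathcal S_n$, and equality follows by dimension.

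By induction, $d_1=N$, $P_1=\mathcal S_1$ and $P_p=\mathcal S_p$. Let $\Theta=\bigoplus\Theta_a$. The image of $I(W_1)=F_1|_{t=1}$ is $(1+\Theta)\mathcal I$.

Every $a$ is divisible by $p$, so every $z\in\mathcal S_p\cap\mathcal I[t^{\pm p}]$ has $z(1)\in(1+\Theta)\mathcal I$. By (9), $1+\Theta$ is onto. Hence $I(W_1)$ is an isomorphism. ∎

## 7. Torsion in the fundamental group

**Proposition 7.1.** *Let $K$ be null-homotopic in a rational homology sphere $Y$. Suppose $M=Y_p(K)\cong Y\#L$, where $L=L(p,1)$ and $p\ge2$. Then the diffeomorphism can be chosen so that $f(\pi_1L)=1$.*

This is immediate if $\pi$ is torsion-free. In general, write
$$Y=A\#S_1\#\cdots\#S_m,\qquad M=A\#S_0\#S_1\#\cdots\#S_m .$$
Here $\pi_1A$ is torsion-free, $S_0=L$, and $S_i=S^3/\Gamma_i$ with $\Gamma_i\neq1$. Call the spherical summands of $M$ *sources* and those of $Y$ *targets*. Suppose, for a contradiction, that $f$ kills no source $\cong L$.

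### Step 1. Free factors

Killing all torsion turns $f$ into an epimorphism of $\pi_1A$ onto itself, hence an isomorphism. So $f$ is injective on $\pi_1A$. By Kurosh's theorem, $f$ sends each aspherical factor into a conjugate of an aspherical factor. It sends each finite factor into a conjugate of a finite factor, or kills it.

Let $\varphi_{ij}:\Gamma_i\to\Gamma_j$ be $f$ followed by projection. Say that $i$ *feeds* $j$ if $\varphi_{ij}$ is nontrivial. Each source feeds at most one target. Each target group is generated by the images of its feeders.

### Step 2. A signature inequality

For $\rho$ of dimension $n$, put $\xi=\sigma+h^1-h^0+n$. This is additive under connected sum, and vanishes for trivial representations on rational homology spheres.

The trace of $p$-surgery is positive definite, so (1) gives $\xi(M,f^*\rho)\le\xi(Y,\rho)$. For representations $\rho$ of $\Gamma_j$, this says
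$$\sum_{i\text{ feeds }j}\xi(S_i,\varphi_{ij}^*\rho)\le\xi(S_j,\rho).\tag{12}$$

For $S=S^3/\Gamma$, [APS, Proposition 2.12] gives
$$\xi(S,\rho)=\frac1{|\Gamma|}\sum_{\gamma\ne1}\nu(\gamma)\big(n-\chi_\rho(\gamma)\big),\qquad \nu(\gamma)=1\pm\cot\tfrac{\theta_1}2\cot\tfrac{\theta_2}2 .$$
Here $\theta_1,\theta_2$ are the rotation angles of $\gamma$, and the sign depends on the orientation.

For $L(p,1)$ we have $\nu=\csc^2(\theta/2)$, so $\xi(L,\cdot)\ge0$. (To check the sign, note that $L(4,1)$ bounds a disc bundle over $\mathbb{RP}^2$ whose double cover has form $\langle+2\rangle$. So $\sigma=+1$ at the character of order two.)

For a cyclic subgroup $C\subset\Gamma$ of order $k$, the Cauchy–Schwarz inequality gives
$$\sum_{C\setminus1}\nu\le\frac{k^2-1}3,\quad\text{with equality exactly when }S^3/C\cong L(k,1).\tag{13}$$
If $b:\pi_1L\to\Gamma$ has image of order $d$, the regular representation satisfies
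$$\xi(L,b^*\mathrm{reg})=|\Gamma|\,p\,(1-d^{-2})/3.\tag{14}$$

Suppose a source $\cong L$ is the only feeder of a target. That target is cyclic of some order $d\mid p$. Applying (12)–(14) to the regular representation forces $d=p$ and shows that the target is $\cong L$.

### Step 3. A target with two feeders

Start at $S_0$ and follow the feeding relation for as long as the next target has only one feeder. Every summand visited is $\cong L$, and no index repeats. We therefore reach a source $\cong L$ whose target $S=S^3/\Gamma$ has a second feeder. Let $b:\mathbb Z/p\to\Gamma$ be the nontrivial map from this source.

By counting, every other target has exactly one feeder. So feeding permutes the indices outside the path. Composing around the cycle through $S$ gives an endomorphism $g$ of $\Gamma$, whose image is that of the second feeder. Thus $g$ is nontrivial, and $g(\Gamma)$ and $b(\mathbb Z/p)$ generate $\Gamma$.

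Chaining (12) around the cycle gives $\xi(S,g^*\rho)+\xi(L,b^*\rho)\le\xi(S,\rho)$. Since $\xi(L,\cdot)\ge0$, every positive power $e$ of $g$ satisfies
$$\xi(L,b^*\rho)\le\frac1{|\Gamma|}\sum_{\gamma\ne1}\nu(\gamma)\big(\chi_\rho(e\gamma)-\chi_\rho(\gamma)\big).\tag{15}$$
For the regular representation, with $d=|b(\mathbb Z/p)|\ge2$, this gives
$$\frac{|\Gamma|}2\le\frac{|\Gamma|\,p\,(1-d^{-2})}3\le\sum_{\ker e\setminus1}\nu.\tag{16}$$

### Step 4. Correction terms

We claim that one of the following holds.

- **(α)** $b$ induces an isomorphism onto $H_1(\Gamma)$, and $g(\Gamma)\subset[\Gamma,\Gamma]$.
- **(β)** $b(\mathbb Z/p)\subset[\Gamma,\Gamma]$, and $g$ is bijective on $H_1(\Gamma)$.

If $H_1(\Gamma)=0$, then (β) holds, so assume otherwise.

The cobordism $W_p$ identifies $\mathrm{Spin}^c(M)$ with $\mathrm{Spin}^c(Y)\times\mathbb Z/p$. This identification is affine over a splitting $H_1(M)=H_1(Y)\oplus\mathbb Z/p$ in which $f_*$ is the projection. The correction-term inequality for negative definite cobordisms [OS, §9] gives
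$$d(M,(\mathfrak s,j))\le d(Y,\mathfrak s)+d(L,j).$$
Since $M\cong Y\#L$, the two sides have the same total sum. So equality holds term by term.

Thus $H_1(M)$ has two splittings, each writing $d$ as a sum of functions of the separate factors. One comes from the summands of $M$. The other comes from the summands of $Y$ together with $\mathbb Z/p$.

Call the character group of a factor an *axis*. For either splitting, the Fourier transform $\hat d$ is supported on the union of the axes. Any subgroup contained in that union lies in a single axis.

Spherical manifolds are Seifert fibred L-spaces. So $d/2$ is their Turaev torsion, up to sign and an additive constant [Ne, §§10–11]. Its Fourier coefficient at a nontrivial character is the Reidemeister torsion of an acyclic complex, and so is nonzero. Hence $\hat d$ is nonzero at every nontrivial point of every spherical axis.

The axis of the target $S$ therefore lies in a single axis of the first splitting, necessarily that of a feeder. That axis in turn lies in a single axis of the second splitting, so the two are equal. Thus one feeder maps isomorphically to $H_1(S)$, and the other maps to zero. This proves the claim.

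### Step 5. The contradiction

We use these facts from the classification of spherical groups.

- Up to conjugacy in $O(4)$, $\Gamma\subset U(2)$.
- Each nontrivial Sylow subgroup has a unique subgroup of prime order. So the factors of any semidirect decomposition of $\Gamma$ have coprime orders.
- A nonabelian $\Gamma$ has $-1$ as its unique involution.
- If $\Gamma$ is nonabelian and $|H_1(\Gamma)|$ is odd, then $\Gamma$ is tetrahedral or icosahedral. In the tetrahedral case, $[\Gamma,\Gamma]=Q_8$ and $|\Gamma|\ge24$. In the icosahedral case, $\Gamma=I^*\times\mathbb Z/l$, with $I^*$ binary icosahedral and $l$ prime to $30$. Only the icosahedral groups are nonsolvable.

*Case (α).* Here $\Gamma=[\Gamma,\Gamma]\rtimes\mathbb Z/p$. So $g(\Gamma)$ is a nontrivial quotient of $\Gamma$ of order prime to $p$, and is therefore perfect. This forces $\Gamma=I^*\times\mathbb Z/p$ and $\ker g=\mathbb Z/p$. Then (16) and (13) give $120(p^2-1)/3\le(p^2-1)/3$, which is false.

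*Case (β).* Choose an idempotent power $e$ of $g$, and put $\Delta=\ker e$. Then
$$\Gamma=\Delta\rtimes e(\Gamma),\qquad\Delta\subset[\Gamma,\Gamma]\subset SU(2).$$
By (16), $\Delta\ne1$. On $\Gamma\cap SU(2)$ we have $\nu=1\pm\cot^2(\theta/2)$, with one fixed sign.

Suppose $k=|\Delta|$ is odd. Then $\Delta$ is cyclic and $k\le|\Gamma|/2$. The minus sign would give $\nu\le1$, contradicting (16). So $\nu=\csc^2(\theta/2)$. Take $\rho$ induced from the sign character of $\{\pm1\}$. The right side of (15) is
$$\frac12\sum_{j=1}^{k-1}\Big(\csc^2\frac{\pi j}k-\sec^2\frac{\pi j}k\Big)=\frac12\Big(\frac{k^2-1}3-(k^2-1)\Big)<0 .$$
This is impossible, since the left side is nonnegative.

Suppose $|\Delta|$ is even. Then $|H_1(\Gamma)|$ is odd, so $\Gamma$ is tetrahedral or icosahedral. The nontrivial normal subgroup $\ker g\subset[\Gamma,\Gamma]$ is either $\{\pm1\}$ or $[\Gamma,\Gamma]$. The first is impossible, because $\Gamma/\{\pm1\}$ contains $(\mathbb Z/2)^2$ and so does not embed in $\Gamma$. Hence $g(\Gamma)\cong H_1(\Gamma)$ is abelian.

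In the icosahedral case $g(\Gamma)$ is central, so together with the cyclic image of $b$ it cannot generate $\Gamma$. In the tetrahedral case the image of $b$ must be a noncentral subgroup of $Q_8$, so $d=4$. Then (16) gives $30\le\sum_{Q_8\setminus1}\nu\le13$. This last contradiction proves the proposition. ∎

**Proof of Theorem A.** Suppose there is a counterexample, and choose it as in Proposition 2.2. By Propositions 7.1 and 6.1, $I(W_1)$ is an isomorphism. By Lemma 4.1(c), $Y_0(K)$ has an $S^1\times S^2$ summand. This contradicts (Ni). ∎
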